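\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{lem}{Lemma}
\newtheorem{cor}[lem]{Corollary}
\newtheorem{theo}[lem]{Theorem}
\newenvironment{pf}{\paragraph{Proof:}}{\hfill\rule{1ex}{1ex}\medskip}
\newcommand{\Link}{\textsf{link}}
\newcommand{\Cut}{\textsf{cut}}
\newcommand{\Expose}{\textsf{expose}}
\newcommand{\Grow}{\textsf{grow}}
\newcommand{\Split}{\textsf{split}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cR}{\mathcal{R}}

\begin{document}

\title{Maintaining Odd Cycle Transversals, Multiway Cuts, and Unique Label
Covers in Fully-Dynamic Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We maintain a cluster hierarchy, resembling that of top trees, over arbitrary graphs
with group labels on their edges, and use it to solve separation problems under
edge insertions and deletions. For any fixed $k$, we maintain a smallest set of
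at most $k$ vertices whose removal makes the graph bipartite, or report that
none exists. We do the same for multiway cut with any number of terminals, and
for unique label cover over any fixed alphabet. All results hold for deleting
either vertices or edges. The algorithms are deterministic and take
$\log^{O(k)}n$ amortized time per update. To our knowledge, no update time
sublinear in $n$ was known for any of the three problems with general $k$.

The applications share one operation. It exposes a few vertices and returns a
constant-size hypergraph recording how $k$ deletions can separate them and
restrict the labels of walks between them.
\end{abstract}

\section{Introduction}
In this paper, we consider parameterized separation problems in a graph that
undergoes edge insertions and deletions. A typical question is whether the
current graph can be made bipartite by removing at most $k$ vertices. In the
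static setting, such questions gave rise to iterative compression \cite{RSV},
important separators \cite{Marx}, and randomized contractions \cite{CCHPP}. For
fixed $k$ they can now be answered in linear time \cite{IOY,RS14,IYY}.

For every fixed $k$, we maintain an optimal solution of size at most $k$, or
report that there is none, in deterministic polylogarithmic amortized time. We
do so for the following problems, with either vertices or edges as the objects
to be removed.
\begin{itemize}
\item {\em Unique label cover}. Each edge carries a partial permutation of a
fixed alphabet. After the removals, the vertices must have a labeling that
respects all remaining edges (Theorem~\ref{thm:ulc} and
Corollary~\ref{cor:variants}).
\item {\em Odd cycle transversal}, and more generally group feedback set over
any fixed finite group (Corollary~\ref{cor:oct}).
\item {\em Multiway cut}. After the removals, no two terminals may be connected.
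There may be any number of terminals, and they may change over time
(Theorem~\ref{thm:multiway}).
\end{itemize}
The previous dynamic results that we know of cover special cases. With $k=0$,
the problems reduce to connectivity and bipartiteness, which have
polylogarithmic algorithms \cite{HK,HLT}. Separating two terminals takes
polylogarithmic time if one vertex or edge may be removed \cite{HLT,HNRS,MPY},
and $n^{o(1)}$ time if a constant number of edges may be removed \cite{JS}.
Polylogarithmic algorithms for general $k$ are known for problems such as vertex
cover and feedback vertex set \cite{IO,AMV,Kor}. There the positive instances
have bounded treewidth. The positive instances of our problems include grids,
expanders, and dense graphs.

Our data structure resembles the top trees of Alstrup, Holm, de Lichtenberg, and Thorup
\cite{AHLT}. They partition the edges of a tree into clusters that meet only in
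boundary vertices. From the outside, a cluster can be treated as a single edge,
and exposing a vertex only disturbs the clusters that have it in their interior.
We use similar clusters, but drop the requirement that a cluster has at most two
boundary vertices. We require instead that any few deletions inside a cluster
can be imitated by equally few deletions on its boundary.

\subsection{Preliminaries}
The vertex set is $V=\{1,\dots,n\}$, and the graph starts with no edges. We fix
integers $k,t\ge1$ and a finite group $\Gamma$ of order $\gamma$. Constant
factors may depend on $k$, $t$, and $\Gamma$, but the exponent in $\log^{O(k)}n$
is at most an absolute constant times $k$. Logarithms are binary.

An edge of a {\em labeled graph} $G$ is a triple $(u,v,\pi)$ with
$\pi\in\Gamma$. Loops and parallel edges are allowed, but no triple occurs
twice. The label of a walk is the product of the labels along it, where an edge
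traversed backwards contributes $\pi^{-1}$.

A {\em point over} $v$ is a pair $(v,g)$ with $g\in\Gamma$. We write $\tilde S$
for the set of points over $S\subseteq V$. An element $h\in\Gamma$ moves $(v,g)$
to $(v,hg)$. Only the identity fixes a point, so each orbit of a subgroup
$\Delta$ consists of $|\Delta|$ points over one vertex.

A {\em hypergraph} is a family of nonempty sets of points, called hyperedges.
Distinct hyperedges may have the same points. All our hypergraphs are symmetric:
$\Gamma$ acts on the hyperedges, and $he$ consists of the points $hx$ with
$x\in e$. The {\em lift} $\tilde G$ of $G$ has a hyperedge $\{(u,g),(v,g\pi)\}$
for each edge $(u,v,\pi)$ and each $g\in\Gamma$.

The points of a set $A$ of hyperedges are those in its members, and its {\em
volume} is $\vol(A)=\sum_{e\in A}|e|$. Call two hyperedges adjacent if they
share a point outside $\tilde S$. The resulting components of $A$ are its {\em
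$S$-components}. Two points outside $\tilde S$ are {\em connected in} $H-S$ if
they are equal or lie in the same $S$-component of $H$. Thus $(u,1)$ and $(v,g)$
are connected in $\tilde G-S$ if and only if $G-S$ has a walk from $u$ to $v$
with label $g$.

We use one data structure as a black box. Holm, de Lichtenberg, and Thorup
\cite{HLT} support edge insertions, edge deletions, and connectivity queries in
an initially edgeless graph on $n^{O(1)}$ nodes, deterministically and in
$O(\log^2n)$ amortized time.

\subsection{Contents}
In \S~\ref{sec:sketch} we describe the interface and apply it to unique label
cover and odd cycle transversal. Multiway cut is treated in
\S~\ref{sec:multiway}. In \S~\ref{sec:method} we relate the techniques to
earlier work. The clusters are defined and analyzed in \S~\ref{sec:clusters},
and in \S~\ref{sec:impl} we maintain them and implement the interface. We end
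with open questions in \S~\ref{sec:concl}.

\section{Sketches}\label{sec:sketch}
Let $X\subseteq V$. A hypergraph $H'$ is a {\em sketch} of $H$ for $X$ if the
following hold.
\begin{itemize}
\item[(S1)] For every $S\subseteq V$, points of $\tilde X\setminus\tilde S$ that
are connected in $H-S$ are connected in $H'-S$.
\item[(S2)] For every $S$ with $|S|\le k$ there is an $S'\supseteq S\cap X$ with
$|S'|\le|S|$ such that points of $\tilde X\setminus\tilde S'$ that are connected
in $H'-S'$ are connected in $H-S$.
\end{itemize}
A sketch of a sketch is again a sketch. Note that deleting a vertex removes all
$\gamma$ points over it at unit cost.

The labeled graph is accessed through three operations.
\begin{description}
\item[$\Link(u,v,\pi)$] inserts an edge.
\item[$\Cut(u,v,\pi)$] deletes an edge.
\item[$\Expose(X)$] where $|X|\le t$, returns a sketch of $\tilde G$ for $X$.
\end{description}

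\begin{theo}\label{thm:main}
There is a deterministic data structure supporting $\Link$, $\Cut$, and
$\Expose$ in $\log^{O(k)}n$ amortized time, such that every returned sketch has
volume $O(1)$.
\end{theo}
We prove Theorem~\ref{thm:main} in \S~\ref{sec:impl}, and first show how to use
it.

\subsection{Unique label cover}
Let $\Gamma$ be the group of permutations of a fixed alphabet $\Sigma$, writing
$a\pi$ for the image of $a$ under $\pi$. A labeling $f$ satisfies the edge
$(u,v,\pi)$ if $f(v)=f(u)\pi$. A {\em solution} is a set $S\subseteq V$ such
that some labeling satisfies all edges of $G-S$. We take $t=2k$.

\begin{lem}\label{lem:compress}
Given a solution $X$ with $|X|\le t$, one $\Expose$ and $O(1)$ further time
suffice to find a minimum solution, or to conclude that none has size at most
$k$. They also suffice to decide whether a given $S\subseteq X$ with $|S|\le k$
is a solution.
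\end{lem}
\begin{pf}
The component of a vertex $x$ in $G-S$ can be satisfied if and only if some
$a\in\Sigma$ is fixed by the labels of all closed walks from $x$. Indeed, $f(x)$
is such a letter for any satisfying $f$. Conversely, given $a$, we can set
$f(v)=a\sigma$, where $\sigma$ is the label of any walk from $x$ to $v$.

Call $S$ {\em good} in a hypergraph $H$ if, for every $x\in X\setminus S$, the
permutations $g$ with $(x,1)$ connected to $(x,g)$ in $H-S$ have a common fixed
letter. A component of $G-S$ that avoids $X$ is a subgraph of $G-X$, and so can
be satisfied. Hence $S$ is a solution if and only if it is good in $\tilde G$.

Let $H':=\Expose(X)$. By (S1), a set that is good in $H'$ is good in $\tilde G$.
By (S2), if $S$ is good in $\tilde G$ and $|S|\le k$, then $S'$ is good in $H'$.
So we look for a smallest good set of size at most $k$ in $H'$. Only vertices in
$X$ or with a point in $H'$ matter, and there are $O(1)$ of them. Finally, if
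$S\subseteq X$ then (S2) forces $S'=S$, so $S$ is a solution if and only if it
is good in $H'$.
\end{pf}

\begin{theo}\label{thm:ulc}
For any fixed $k$ and $\Sigma$, we can maintain a minimum solution to unique
label cover, or report that no solution has size at most $k$, in $\log^{O(k)}n$
amortized time per edge insertion or deletion.
\end{theo}
\begin{pf}
We store a subgraph $G'$ of $G$ in the structure of Theorem~\ref{thm:main},
together with a minimum solution $X$ for $G'$, where $|X|\le k$. The other edges
of $G$ wait in a queue. An inserted edge joins the queue. A deleted edge is
taken out of the queue or $\Cut$ from $G'$. In the latter case $X$ remains a
solution, and Lemma~\ref{lem:compress} makes it minimum again.

After each update, we repeat the following while the queue is nonempty. We
$\Link$ its first edge $(u,v,\pi)$ into $G'$ and apply Lemma~\ref{lem:compress}
to the solution $X\cup\{u\}$. If we get a solution of size at most $k$, it
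replaces $X$ and the edge leaves the queue. Otherwise we $\Cut$ the edge again
and stop, reporting that $G$ has no solution of size at most $k$. This is
correct because a subgraph of $G$ has none.

If the queue runs empty, then $G'=G$ and we report $X$. All repetitions but the
last are charged to the insertion of the edge leaving the queue. So each update
uses an amortized constant number of operations from Theorem~\ref{thm:main}.
\end{pf}

\subsection{Concrete applications}
A {\em partial permutation} on an edge demands, in addition, that $f(u)$ lies in
its domain. A partial identity on a loop thus gives a vertex a list of allowed
letters.

\begin{cor}\label{cor:variants}
Theorem~\ref{thm:ulc} remains true with any of the following changes.
\begin{itemize}
\item[(a)] Edges carry partial permutations.
\item[(b)] The vertices of a set fixed in advance may not be removed.
\item[(c)] We remove edges instead of vertices, and each edge is declared
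removable or not when it is inserted.
\end{itemize}
\end{cor}
\begin{pf}
We reduce in the order (c), (b), (a). The number of vertex names stays
$n^{O(1)}$, each update becomes $O(1)$ updates, and repeated triples are handled
with counters.

For (c), replace each removable edge $(u,v,\pi)$ by $(u,w,\pi)$ and
$(w,v,\mathrm{id})$ with a new vertex $w$. Only the new vertices may be removed.

For (b), replace each protected vertex by $k+1$ copies. An edge between distinct
vertices is placed between all pairs of their copies, and a loop is placed at
every copy. After $k$ removals some copy survives, and all copies may take its
letter. Hence a minimum solution of size at most $k$ contains no copies and is a
minimum solution of the original instance.

For (a), use the alphabet $\Sigma\times\mathbb Z_2$. Extend a partial
permutation with domain $D$ to a permutation $\pi$. Replace it by two parallel
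edges, with $(a,b)\mapsto(a\pi,b)$ and $(a,b)\mapsto(a\pi,b+[a\notin D])$. A
labeling satisfies both exactly when its first coordinates satisfy the partial
permutation and its second coordinates agree.
\end{pf}

\begin{cor}\label{cor:oct}
In $\log^{O(k)}n$ amortized time per update, we can maintain a smallest set of
at most $k$ vertices, or of at most $k$ edges, that meets all odd cycles, or
report that there is none. More generally, with edge labels from a fixed finite
group, the same holds for meeting all cycles whose label is not the identity.
\end{cor}
\begin{pf}
Let $\Sigma$ be the group, acting on itself by right multiplication. Only the
identity fixes a letter, so a graph can be satisfied if and only if all its
cycles have the identity as label. For odd cycles, take $\mathbb Z_2$ and label
every edge with the nonzero element.
\end{pf}

\section{Multiway cuts}\label{sec:multiway}
Now $G$ is an ordinary graph with a set $Z$ of terminals. An update inserts or
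deletes an edge, or adds a vertex to $Z$ or removes one from it. A set $S$ {\em
separates} $Y\subseteq Z$ if no component of $G-S$ contains two vertices of $Y$.
As in Corollary~\ref{cor:variants}, a fixed set of vertices may be protected
from removal, and the edge version reduces to the vertex version.

With a constant number of terminals, this is a unique label cover problem with
one letter for each terminal. The next lemma shows that a constant number always
suffices, though we do not know which ones. Put $d=(k+1)(k+3)$.

\begin{lem}\label{lem:witness}
Suppose that some set $X$ of at most $k+1$ vertices, protected or not, separates
$Z'\subseteq Z$. Then there is $Y\subseteq Z'$ with $|Y|\le d$ such that every
set of at most $k$ vertices separating $Y$ separates $Z'$.
\end{lem}
\begin{pf}
For $x\in X$, let $Z_x$ consist of the vertices of $Z'$ in components of $G-X$
adjacent to $x$. Put $k+2$ vertices of each $Z_x$ into $Y$, or all of them if
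there are fewer. Also put $X\cap Z'$ into $Y$.

Let $S$ separate $Y$, with $|S|\le k$. If $|Z_x|\ge k+2$, then two of the chosen
vertices lie in components of $G-X$ that avoid $S$, so $x\in S$. Suppose a path
in $G-S$ joins two vertices of $Z'$. It must meet $X$. Each end is either in $X$
or in $Z_x$, where $x$ is the nearest vertex of $X$ on the path. As $x\notin S$,
we have $Z_x\subseteq Y$. Thus both ends are in $Y$, a contradiction.
\end{pf}

\begin{theo}\label{thm:multiway}
We can maintain a minimum multiway cut, or report that none has size at most
$k$, in $\log^{O(k)}n$ amortized time per update, regardless of the number of
terminals.
\end{theo}
\begin{pf}
Consider the functions $h(v)=(av\bmod P)\bmod d^2$, for primes $P=O(d^2\log n)$
and $0<a<P$. By Fredman, Koml\'os, and Szemer\'edi \cite{FKS}, for every set of
at most $d$ vertices, one of these $O(\log^2n)$ functions is injective on it.

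For each $h$ we maintain an instance $I_h$ of Corollary~\ref{cor:variants} with
$d^2$ letters. All edges carry the identity, and each terminal $z$ has the list
$\{h(z)\}$. Every multiway cut solves every $I_h$. A solution of $I_h$ separates
every set of terminals on which $h$ is injective.

Suppose there is no multiway cut of size at most $k$. Choose a minimal
$Z'\subseteq Z$ that cannot be separated by $k$ removals, and let $z\in Z'$.
Adding $z$ to a cut for $Z'\setminus\{z\}$ gives a set $X$ as in
Lemma~\ref{lem:witness}. If $h$ is injective on the resulting $Y$, then $I_h$
has no solution of size at most $k$. So we report failure whenever some instance
does, and this happens exactly when it should.

Otherwise each $I_h$ has a current minimum solution $S_h$, no larger than a
minimum multiway cut. Apply Lemma~\ref{lem:witness} with $Z'=Z$ and with $X$
such a cut. For $h$ injective on $Y$, the set $S_h$ separates $Z$. To recognize
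such a set, we test each $S_h$ against each $I_{h'}$ by applying
Lemma~\ref{lem:compress} to the solution $S_h\cup S_{h'}$ of $I_{h'}$. A set
that passes all tests separates every pair of terminals, so we report it.
\end{pf}

\section{Methodological remarks}\label{sec:method}
\subsection{Top trees and dynamic treewidth}
From top trees \cite{AHLT} we take the edge-induced clusters, their boundary
vertices, and the $\Expose$ operation. Top trees, too, can be arranged in levels of
geometrically decreasing size. It is also noted there that a cluster can be
contracted to an edge or a label. Our levels contract clusters to hyperedges.

Korhonen \cite{Kor} extended top trees to graphs of bounded treewidth, using
well-linked clusters. His clusters have small boundaries because the treewidth
is small, whereas ours may have large ones. Our condition on clusters is a
symmetric, bounded-order relative of well-linkedness and of the titanic sets of
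Robertson and Seymour \cite{RS91}. Splitting along violations of such a
condition, with a potential on boundary sizes, appears in \cite{CDK,Kor}.

\subsection{Sparsifier hierarchies}
Stacking sparsifiers and rebuilding the smaller ones more often is a standard
plan \cite{GRST,JS}. Its usual weakness is that each level multiplies the number
of updates, which leads to $n^{o(1)}$ bounds. Meierhans, Probst Gutenberg, and
Yeh \cite{MPY} avoid this for spanning trees and $2$-edge connectivity, using
expander decompositions. We avoid it because refining a cluster does
not change the boundary of the cluster above it.

\subsection{Static separation algorithms}
Lemma~\ref{lem:compress} is a form of iterative compression \cite{RSV}, and the
queue in Theorem~\ref{thm:ulc} is the delayed insertion of Eppstein et
al.~\cite{EGIS}. Small static equivalents of cut problems are given by Kratsch
and Wahlstr\"om \cite{KW}. Using a covering family to find separations with two
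large sides comes from Chitnis et al.~\cite{CCHPP}. Aamand et al.~\cite{AKL} use
sampled subgraphs to discover sparse cuts under deletions. Our enumeration of
small pieces follows Fomin and Villanger \cite{FV}.

The main additional difficulty here is that a vertex has many points but costs
only one deletion. A structure that merely preserves cuts in $\tilde G$ loses
track of which points belong together. We therefore keep the whole hierarchy
symmetric, and measure progress by the symmetry of a cluster as well as by its
boundary.

\section{Solid clusters}\label{sec:clusters}
A {\em clustering} of a hypergraph $H$ consists of a set $T\subseteq V$ of {\em
boundary vertices} and a partition of the hyperedges into {\em clusters}. We
require that $\Gamma$ permutes the clusters, and that each point outside
$\tilde T$ belongs to at most one cluster.

The {\em boundary} $\partial C$ of a cluster $C$ is the set of its points in
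$\tilde T$. Its {\em stabilizer} is $\Delta(C)=\{h:hC=C\}$, and its {\em
translates} are the clusters $hC$. A subset of $C$ is {\em invariant} if
$\Delta(C)$ maps it to itself. The requirements give the following fact.
\begin{itemize}
\item[$(*)$] If $v\notin T$ has a point in $C$, then its points in $C$ form one
$\Delta(C)$-orbit, and its other points lie in translates of $C$.
\end{itemize}
The {\em reduced hypergraph} $H'$ has a hyperedge $\partial C$ for each cluster
with nonempty boundary.

We call $C$ {\em solid} if the following holds for every set $S$ of at most $k$
vertices that all have points in $C$. There is a set $W\subseteq T$ with
$|W|\le|S\setminus T|$ such that all points of $\partial C$ outside
$\tilde S\cup\tilde W$ lie in one $S$-component of $C$. For example, when
$\Gamma$ is trivial, the clusters of a top tree are solid.

\begin{lem}\label{lem:reduce}
If all clusters are solid, then $H'$ is a sketch of $H$ for every
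$X\subseteq T$.
\end{lem}
\begin{pf}
A chain of hyperedges in $H-S$ can pass between clusters only at boundary
points. This gives (S1).

For (S2), pick one cluster $C$ from each orbit of clusters. Let $S_C$ be the set
of vertices of $S$ with a point in $C$, and let $W_C$ be the set that solidity
provides for $S_C$. By $(*)$ the sets $S_C\setminus T$ are disjoint. Hence
$S'=(S\cap T)\cup\bigcup_CW_C$ has at most $|S|$ vertices. In each picked
cluster, and by symmetry in every cluster, the boundary points outside
$\tilde S'$ lie in one $S$-component. So points connected in $H'-S'$ are
connected in $H-S$.
\end{pf}

We next identify two kinds of obstacles whose absence makes a cluster solid.
They depend on a parameter $0<\varphi<1$, and we put $q=k\gamma/\varphi$.

\subsection{Sparse components}
\begin{lem}\label{lem:family}
There is a family $\cR$ of $(\varphi^{-1}\log n)^{O(k)}$ subsets of $V$, with
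constant time membership tests, that has the following property. For every $S$
with $|S|\le k$ and all nonnegative weights $w$ on $V$, some $R\in\cR$ has
$S\subseteq R$ and $w(R\setminus S)\le\varphi\, w(V)/(k\gamma+1)$.
\end{lem}
\begin{pf}
Take the first $\lceil k(k\gamma+1)\varphi^{-1}\log n\rceil$ primes. For each
such prime, $\cR$ contains every union of at most $k$ residue classes. Given
$S$, let $R_P$ be the union of the classes modulo $P$ that meet $S$. A nonzero
difference of two vertices has at most $\log n$ prime divisors. So each
$v\notin S$ lies in $R_P$ for at most $k\log n$ primes, and averaging over $P$
gives the claim.
\end{pf}

For $R\in\cR$, an $R$-component $K$ of a cluster $C$ is {\em sparse} if it has
at most $\varphi\,\vol(K)$ points in $\tilde R$, and $\vol(K)\le\vol(C)/2$.

\begin{lem}\label{lem:giant}
If $C$ has no sparse component and $|S|\le k$, then at most one $S$-component of
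$C$ has volume more than $q$.
\end{lem}
\begin{pf}
Suppose there are two, and let $A$ be the one of smaller volume. Let $w(v)$
count the pairs $(e,x)$ where $e\in A$ and $x\in e$ is a point over $v$. Then
$w(V)=\vol(A)$. Choose $R$ by Lemma~\ref{lem:family}. As $S\subseteq R$, the set
$A$ is a union of $R$-components $K$ of $C$, each of volume at most $\vol(C)/2$.

If $A$ has no point in $\tilde R\setminus\tilde S$, then it is a single
$R$-component. It has at most $k\gamma=\varphi q$ points in $\tilde R$, so it is
sparse.

Otherwise, since $A$ is an $S$-component, each $K$ has some number $r_K\ge1$ of
points in $\tilde R\setminus\tilde S$. So $K$ has at most
$k\gamma+r_K\le(k\gamma+1)r_K$ points in $\tilde R$. Moreover,
\[\sum_K(k\gamma+1)r_K\le(k\gamma+1)\,w(R\setminus S)\le\varphi\sum_K\vol(K).\]
Hence some $K$ is sparse.
\end{pf}

\subsection{Defects}
Given $C$ and $S$, call the points of $\partial C\setminus\tilde S$ {\em loose}.
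Each loose point lies in exactly one $S$-component. Write $\Delta=\Delta(C)$ and
$j=|\Delta|\cdot|S\setminus T|$.

A {\em defect} of $C$ is a pair $(S,\cA)$, where $|S|\le k$ and $\cA$ is a
family of $S$-components of $C$ permuted by $\Delta$, such that the following
hold.
\begin{itemize}
\item[(D1)] The members of $\cA$ have volume at most $q$ and form at most $k+1$
orbits. Each vertex of $S$ has a point in some member. If two orbits are called
adjacent when a vertex of $S\setminus T$ has points in members of both, then the
orbits form a connected graph.
\item[(D2)] The members together contain more than $j$ loose points.
\item[(D3)] Each invariant member misses more than $j$ loose points of $C$.
\end{itemize}

\begin{lem}\label{lem:solid}
A cluster with no sparse component and no defect is solid.
\end{lem}
\begin{pf}
Let $S$ be as in the definition of solidity. Call an $S$-component small if its
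volume is at most $q$. By Lemma~\ref{lem:giant}, at most one is not small.

A set of at most $j$ points that is closed under $\Delta$ lies over at most
$|S\setminus T|$ vertices. Thus, if the small components contain at most $j$
loose points, we can take $W$ to be the vertices under these points. Likewise,
if an invariant component misses at most $j$ loose points, we can take the
vertices under the missed points. We assume that neither case occurs, and
construct a defect.

Choose $|S\setminus T|+1$ orbits of loose points in small components. The
components containing them form at most $k+1$ orbits. Divide these into
connected groups under the adjacency in (D1). Each vertex of $S\setminus T$ has
points in at most one group. So some group $\cA$ contains more orbits of loose
points than there are vertices of $S\setminus T$ with a point in it.

Let $S'$ be the set of vertices of $S$ with a point in a member of $\cA$. The
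members are also $S'$-components, and $(S',\cA)$ satisfies (D1) and (D2). Points
that are loose for $S$ are loose for $S'$, and replacing $S$ by $S'$ does not
increase $j$. So (D3) follows from our assumption.
\end{pf}

\subsection{Peeling}
Let $\cA$ be a family of disjoint, nonempty, proper subsets of $C$, permuted by
$\Delta(C)$. The {\em overlap} of $K\in\cA$ is the number of its points that
also belong to $C\setminus K$. To {\em peel} $\cA$, we first add the vertices
under all these points to $T$. We then make each member of $\cA$ a cluster. The
remainder of $C$, if nonempty, stays a cluster. The corresponding change is made
in every translate of $C$.

The result is again a clustering. The remainder has stabilizer $\Delta(C)$, and
the peeled sets have subgroups of $\Delta(C)$ as stabilizers.

\begin{lem}\label{lem:potential}
There are a constant $\Lambda\ge1$, independent of $\varphi$, and a function $g$
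with $g(0)=0$ and $g(x)\ge x$, such that
\[\Phi=\sum_Cg\bigl(|\Delta(C)|\cdot|\partial C|\bigr)\]
has the following properties.
\begin{itemize}
\item[(a)] Adding a vertex to $T$ raises $\Phi$ by at most $\gamma^2\Lambda$,
and a new cluster with at most two points contributes at most $2\gamma\Lambda$.
\item[(b)] A peel raises $\Phi$ by at most $2\gamma\Lambda$ times the total
overlap of the peeled sets in all translates.
\item[(c)] Peeling the family of a defect does not raise $\Phi$.
\end{itemize}
In (b) and (c), the additions to $T$ are included.
\end{lem}
\begin{pf}
Put $E=2k(k+1)\gamma^3$, and define $g$ by $g(0)=0$ and
\[g(x)-g(x-1)=(E+1)(E+2)^{\min\{x-1,\,E+1\}}.\]
Let $\Lambda$ be the largest of these increments. The function $g$ is convex,
hence superadditive, and $g(m)=(E+2)^m-1$ for $m\le E+1$. Write
$\mu(C)=|\Delta(C)|\cdot|\partial C|$. A new boundary vertex adds at most
$\gamma$ points to boundaries, one cluster for each, and this gives (a).

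Consider a peel of $C$ into pieces $P$, including the remainder. Let $s$ be the
sum of the overlaps within $C$, and let $z=|\partial C|$ before the peel. The
shared points form a set closed under $\Delta(C)$. So by $(*)$, only shared
points of $C$ become boundary points, and there are at most $s$ of them.
Counting boundary points once for each piece containing them adds at most $s$
more. Hence
\[\sum_P\mu(P)\le|\Delta(C)|\,(z+2s)\le\mu(C)+2\gamma s.\]
Superadditivity now gives (b).

For a defect, $s\le(k+1)\gamma\cdot k\gamma$, so $\sum_P\mu(P)\le\mu(C)+E$. We
claim that $\mu(P)<\mu(C)$ for each piece. By $(*)$, the cluster $C$ has exactly
$j$ points in $\tilde S$ that were not on its boundary, and all new boundary
points are among them. Thus $|\partial P|\le z+j-m_P$, where $m_P$ is the number
of loose points that $P$ misses. For the remainder, $m_P>j$ by (D2). For an
invariant member, $m_P>j$ by (D3). Any other member has
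$|\Delta(P)|\le|\Delta(C)|/2$ and $|\partial P|\le z+j<2z$, since $z>j$ by (D2).
This proves the claim.

Let $x=\mu(C)$. Move units from the other values $\mu(P)$ to the largest one,
until it reaches $x-1$ or the others are all zero. By convexity, this does not
decrease the sum of the $g$-values. Afterwards the others add up to at most
$E+1$. So at most $E+1$ are nonzero, and each is at most $m=\min\{x-1,E+1\}$.
Therefore
\[\sum_Pg(\mu(P))\le g(x-1)+(E+1)g(m)\le g(x),\]
which is (c).
\end{pf}

\section{Implementing sketches}\label{sec:impl}
We first build a {\em level}, which maintains a solid clustering of a changing
hypergraph and reports the changes to the reduced hypergraph. We then stack
$O(\log n)$ levels.

\subsection{Streams}
The input to a level is an initial hypergraph followed by a stream of
operations. The {\em external} operations are $\Link$, $\Cut$, and $\Expose$.
Here $\Link$ adds the $\gamma$ lifts of an edge, $\Cut$ removes an orbit of
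$\gamma$ hyperedges that are the lifts of an edge, and $\Expose$ merely names
some vertices. There are also two {\em internal} operations. Both preserve
symmetry.
\begin{description}
\item[$\Grow(v)$] where $v$ has not yet occurred in the hypergraph or in an
operation, puts each point over $v$ into exactly one hyperedge. This is an
existing hyperedge, or a new one containing only points over $v$.
\item[$\Split$] replaces each hyperedge $e$ of one orbit by nonempty hyperedges
with union $e$. The new hyperedges are listed explicitly, except that one may
inherit the name of $e$ and be given by the points that leave $e$.
\end{description}
The {\em length} of a stream is the size of its description. Its {\em weight} is
the volume of the final hypergraph plus that of all hyperedges removed by
$\Cut$. The weight of a prefix never exceeds that of the whole stream.

\begin{lem}\label{lem:level}
There is a constant $\rho\ge2\gamma$ for which the following holds. Suppose a
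stream has weight $N$, length $M\le n^{O(1)}$, and $r$ external operations, and
that we are given $\ell=O(\log n)$ with $\ell\ge\log N+2$. Then we can maintain
a clustering into solid clusters, with every vertex named by an external
operation so far in $T$, in total time $(N+M)\log^{O(k)}n$.

The changes to the reduced hypergraph are output as a stream with the same $r$
external operations. This stream has weight at most $N/4+\rho r/2$ and length
$O(N\log n+r)$.
\end{lem}
The proof occupies the next three subsections. We set
$\varphi=1/(12\gamma^2\Lambda\ell)$, so $q=O(\log n)$ and
$|\cR|=\log^{O(k)}n$. We also use the usual halving argument, in a form that
allows growth.

\begin{lem}\label{lem:halving}
Suppose some sets have sizes that may decrease, and that increase by at most $U$
in total, initial sizes included. Suppose also that sets are divided into parts.
Then the parts having at most half the size of the divided set have total size
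at most $U(\log U+2)$.
\end{lem}
\begin{pf}
Consider the sum of $x\log x$ over all sizes $x$. A unit increase raises it by
at most $\log U+2$. A division lowers it by at least the total size of the parts
in question.
\end{pf}

\subsection{Maintaining one level}
Initially $T$ is empty and all hyperedges form one cluster. The operations are
handled as follows.
\begin{itemize}
\item For $\Grow$, each new hyperedge becomes a cluster of its own. For
$\Split$, the parts of $e$ stay in the cluster of $e$.
\item For an external operation, we first add its vertices to $T$. For $\Link$,
each new hyperedge becomes a cluster of its own. For $\Cut$, we peel the
affected hyperedges as singletons, unless they are singleton clusters already,
and remove them. Then we pass the operation to the output.
\end{itemize}
Whenever a vertex that has points in the hypergraph enters $T$, we output a
$\Grow$. This is legal, for the vertex has not occurred in the output before,
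and each of its points lies in one cluster. For each peel of a cluster with
nonempty boundary, we output a $\Split$ of that boundary into the nonempty
boundaries of the pieces. Only those of the peeled sets are listed.

Some hyperedges are {\em pending}. After initialization, and after each
operation, we apply the first applicable rule below until none applies.
\begin{enumerate}
\item If a point over $v\notin T$ lies in more than $q$ hyperedges, add $v$ to
$T$.
\item If a cluster $C$ has a sparse component $K$, peel the $\Delta(C)$-orbit of
$K$.
\item If a hyperedge $e$ is pending, search for a defect with $e$ in one of its
members. If there is one, peel it. If not, $e$ ceases to be pending.
\end{enumerate}
To {\em flag} a point $x$ in a cluster means to make all hyperedges of the
cluster containing $x$ pending, provided there are at most $q$ of them.
Hyperedges become pending on the following occasions.
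\begin{itemize}
\item[(P1)] All initial, new, and modified hyperedges become pending.
\item[(P2)] When $v$ enters $T$, all hyperedges with a point over $v$ become
pending. Also, if a cluster gains boundary points and had at most $q+2k\gamma$
before, we flag all its boundary points.
\item[(P3)] In a peel, all peeled hyperedges become pending. In the remainder,
we flag the points it shares with peeled sets.
\end{itemize}

\begin{lem}\label{lem:pending}
Every defect has a pending hyperedge in one of its members.
\end{lem}
\begin{pf}
This holds initially, and Rule~3 only releases hyperedges that lie in no defect.
Consider a defect $(S,\cA)$ just after some other change. We show that it was a
defect before, or that the change made one of its hyperedges pending.

Internal operations alter no boundary or stabilizer of an existing cluster. If
the members of $\cA$ contain no new or modified hyperedge, they were
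$S$-components before, so the defect is old. Otherwise (P1) applies. It also
covers the clusters made by $\Link$. Removing a singleton cluster creates no
defect.

Suppose $v$ entered $T$. If a member has a point over $v$, then (P2) applies.
Otherwise $v\notin S$, and (D1) and (D2) held before. If (D3) did not, then some
member contained all but at most $k\gamma$ loose points. The boundary then had
at most $q+2k\gamma$ points, so all boundary points were flagged. By (D2), some
member contains a loose point. All hyperedges of the cluster containing this
point lie in that member, so there are at most $q$, and they became pending.

Finally, suppose $C$ was divided by a peel, after the additions to $T$. Defects
in peeled sets are covered by (P3). So is a defect of the remainder in which a
member has a point outside $\tilde S$ that is shared with a peeled set. In any
other defect of the remainder, the members were $S$-components of $C$. The
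stabilizer is unchanged, and loose points of the remainder were loose in $C$. So
this was a defect of $C$.
\end{pf}

When no rule applies, there are no sparse components and no defects. All
clusters are then solid by Lemma~\ref{lem:solid}.

\subsection{The size of the output}
For the analysis, we retain the clusters removed by $\Cut$. There are never more
than $N$ clusters. Peeling $m$ sets from a cluster raises the number of clusters
by at least $m/2$, so at most $2N$ sets are ever peeled.

By Lemma~\ref{lem:halving}, the sets peeled by Rule~2 have total volume at most
$N\ell$. Those peeled by Rule~3 have total volume at most $2Nq$, and those
peeled for $\Cut$ at most $N$. The total peeled volume is therefore
$O(N\log n)$, and the output has length $O(N\log n+r)$.

The weight of the output is $\sum_C|\partial C|\le\Phi$ at the end. Initially
$\Phi=0$. Internal operations leave $\Phi$ unchanged, since they alter no
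boundary or stabilizer and create only clusters with empty boundary. By
Lemma~\ref{lem:potential}, the other steps contribute as follows.
\begin{itemize}
\item An external operation adds at most $(t+6)\gamma^2\Lambda$. We define
$\rho$ as twice this number.
\item Rule~1 is applied at most $N/q\le\varphi N$ times, adding at most
$\gamma^2\Lambda\varphi N$.
\item A set $K$ peeled by Rule~2 has overlap at most $\varphi\,\vol(K)$, so this
rule adds at most $2\gamma\Lambda\varphi N\ell$.
\item Rule~3 adds nothing.
\end{itemize}
The total is at most $\rho r/2+3\gamma^2\Lambda\varphi N\ell=\rho r/2+N/4$, as
required.

\subsection{The running time}
We store the action of $\Gamma$ on hyperedges and clusters by pointers. For each
cluster we store its volume and its boundary with its size. For each of its
points we store the list and number of its hyperedges containing that point.
With balanced search trees, all this takes $O(\log n)$ time per unit of initial
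volume, stream length, and peeled volume. It also lets us detect when Rule~1
applies.

\paragraph{Finding sparse components.}
For each $R\in\cR$ we keep a bipartite graph in the connectivity structure of
\cite{HLT}. It has a node for each hyperedge, and a node $(C,x)$ for each
cluster $C$ and each point $x\notin\tilde R$ of $C$. The node $(C,x)$ is
adjacent to the hyperedges of $C$ containing $x$. The components of this graph
are the $R$-components of the clusters.

Each hyperedge stores the name of its component. Each component stores its
volume and a dictionary of its points in $\tilde R$, with multiplicities. The
dictionary gives the number of distinct such points.

After initialization, no update merges two old components. For $\Grow$ and
$\Link$, we attach new leaves or create new components. For $\Split$, we first
add the listed hyperedges, whose neighbors all lie in one component, and then
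delete the incidences that are lost. For a peeled set $K$ with a point
$x\notin\tilde R$, we add a node $(K,x)$ adjacent to the hyperedges of $K$
containing $x$. These all lie in one component. We then delete their edges to
$(C,x)$. Isolated point nodes are discarded. In all there are $O(N\log n+M)$
edge updates.

After each edge deletion we ask whether its ends are still connected. If not, we
traverse the two new components in lockstep until one is exhausted, and move its
data to a new record. The number of steps is proportional to the smaller volume,
plus a constant. By Lemma~\ref{lem:halving}, this totals $O((N+M)\log n)$ steps.

Each cluster has a priority queue, ordered by volume, of its $R$-components $K$
with at most $\varphi\,\vol(K)$ points in $\tilde R$, over all $R\in\cR$. A peel
moves the entries of the peeled sets by scanning these sets. Whenever the queue
or the volume of a cluster changes, we compare the smallest entry with half that
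volume. This detects when Rule~2 applies. The total time is
$|\cR|(N+M)\log^{O(1)}n$.

\paragraph{Finding defects.}
To search from a hyperedge $e$ of $C$, we try all runs of the following
procedure. Start a component with $e$, and process the points of its hyperedges
in a fixed order. On first meeting a vertex, declare it {\em blocked} or {\em
open}. For a point over an open vertex, add all hyperedges of $C$ containing it
to the component. When the component is complete, either stop, or start another
component at a hyperedge of $C$ with a point over a blocked vertex outside $T$.

A run is abandoned as soon as it would exceed $k$ blocked vertices, $k+1$
components, or volume $q$ in a component. On stopping, let $S$ be the set of
blocked vertices, close the family of components under $\Delta(C)$, and test
(D1)--(D3).

A defect $(S,\cA)$ containing $e$ is found by a run that blocks exactly the
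vertices of $S$ and explores one member of each orbit. To see this, note that a
vertex with a point in some member of an orbit has a point in every member of
that orbit. So the connectivity in (D1) lets the run reach each orbit in turn,
and it meets all of $S$.

A run makes at most $(k+1)q$ declarations, of which at most $k$ are blocks. It
restarts at most $k$ times. Since Rule~1 does not apply, each restart has at
most $k\gamma q$ choices. A search thus takes $\log^{O(k)}n$ time.

Hyperedges become pending $O(N+M)$ times through (P1), $O(Nq^2)$ times through
(P2), and $O(Nq\log n)$ times through (P3). Each search either releases a
pending hyperedge or causes a peel. All searches therefore take
$(N+M)\log^{O(k)}n$ time. This completes the proof of Lemma~\ref{lem:level}.

\subsection{Stacking the levels}
We can now prove Theorem~\ref{thm:main}. Let $2^L$ be the least power of two
that is at least $2\gamma^2n^2$, an upper bound on $\vol(\tilde G)$. Put
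$\tau_i=2^{L-i}$ and $\ell=\log(\rho\tau_0)+2$.

Let $H_0=\tilde G$. For $i=1,\dots,L$, level $i$ takes $H_{i-1}$ as input and
has $H_i$ as its reduced hypergraph. Each operation on $G$ is given to level $1$
and passed up through all levels. After every $\tau_i$-th operation has been
answered, level $i$ is restarted from the current $H_{i-1}$, lower levels first.
The time between two restarts is a {\em phase}. Each phase of level $i+1$ lies
within a phase of level $i$.

Let $r$ be the total number of operations, and put $\sigma_i=\min\{\tau_i,r\}$.
Then $\sigma_{i-1}\le2\sigma_i$. We claim that in every phase of level $i$, the
input has weight at most $\rho\sigma_{i-1}$ and the output has weight at most
$\rho\sigma_i$. The input to level $1$ has weight at most $2\gamma r$, and also
at most $\tau_0+2\gamma\tau_1\le2\gamma\tau_0$. So it has weight at most
$\rho\sigma_0$. Given the bound on the input to level $i$, our choice of $\ell$
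is valid, and Lemma~\ref{lem:level} bounds the weight of its output by
\[\rho\sigma_{i-1}/4+\rho\sigma_i/2\le\rho\sigma_i.\]
This in turn bounds the input to each phase of level $i+1$, proving the claim.

After $\Expose(X)$ has been processed, all clusters are solid and $X$ consists
of boundary vertices on every level. By Lemma~\ref{lem:reduce}, each $H_i$ is a
sketch of $H_{i-1}$ for $X$. Hence $H_L$ is a sketch of $\tilde G$ for $X$. We
return $H_L$, whose volume is at most $\rho\sigma_L=\rho$.

It remains to add up the time. The input to a phase of level $1$ has length
$O(\sigma_1)$. For $i>1$, the input to a phase of level $i$ is part of the
output of a phase of level $i-1$. It therefore has length
$O(\sigma_{i-2}\log n)=O(\sigma_i\log n)$. By Lemma~\ref{lem:level}, a phase of
level $i$ takes $\sigma_i\log^{O(k)}n$ time. There are at most $1+r/\tau_i$
phases, so each of the $O(\log n)$ levels takes $r\log^{O(k)}n$ time in all.
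This proves Theorem~\ref{thm:main}.

\section{Concluding remarks}\label{sec:concl}
We have shown that a cluster hierarchy like that of top trees can be maintained over
arbitrary labeled graphs, once bounded boundaries are replaced by solidity. This
gives polylogarithmic update times for odd cycle transversal, multiway cut, and
unique label cover with any fixed number of removals.

Our bounds are amortized, and the constants grow rapidly with $k$ and the
alphabet. The exponent of the logarithm also grows with $k$. The bound is still
of the form $f(k)\,n^{o(1)}$ for a fixed alphabet, as one sees by comparing $k$
with $\sqrt{\log n}$. We leave open whether $f(k)\log^{O(1)}n$ is possible, and
whether the bounds can be made worst-case.

\end{document}
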